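\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{claimproof}{\noindent\textit{Proof of Claim~\thetheorem.}}{\hfill$\diamondsuit$\medskip}

\title{Planar graphs are $(4,2)$-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{$(4,2)$-choosable} if it can be properly colored from any lists of size four in which adjacent vertices have at most two colors in common. We show that every planar graph is $(4,2)$-choosable. This answers a question of Kratochv\'il, Tuza, and Voigt (Journal of Graph Theory 1998), and neither of the two parameters can be improved. The result extends to all graphs with no $K_5$ minor. It also holds for the more general conflict coloring problem in which each edge forbids a matching of at most two color pairs, provided that these pairs are consistent on triangles.
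\end{abstract}

\maketitle

\section{Introduction}

All graphs in this paper are finite and simple. A \emph{list assignment} $L$ of a graph $G$ gives each vertex $v$ a finite set $L(v)$ of colors, and an \emph{$L$-coloring} is a proper coloring $\phi$ with $\phi(v)\in L(v)$ for every $v$. We call $L$ a \emph{$(k,s)$-list assignment} if $|L(v)|\ge k$ for every vertex $v$ and $|L(u)\cap L(v)|\le s$ for every edge $uv$. If $G$ has an $L$-coloring for every $(k,s)$-list assignment $L$, then $G$ is \emph{$(k,s)$-choosable}. The case $s=k$ is ordinary $k$-choosability, and the case $s<k$ is known as \emph{choosability with separation}.

We study this problem through the color pairs that each edge forbids. A \emph{conflict assignment} consists of a list assignment $L$ and, for each edge $uv$, a matching $M_{uv}$ between $\{u\}\times L(u)$ and $\{v\}\times L(v)$. The edges of these matchings are called \emph{conflicts}, and the two colors in a conflict are said to \emph{conflict} with each other. A \emph{coloring} chooses a color from each list so that no two chosen colors conflict. In a \emph{$(k,s)$-conflict assignment}, each list has at least $k$ colors and each edge has at most $s$ conflicts. Every $(k,s)$-list assignment becomes a $(k,s)$-conflict assignment when we match equal colors at adjacent vertices.

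\subsection{Background}
Thomassen \cite{Thomassen} proved that planar graphs are $5$-choosable, and Voigt \cite{Voigt} showed that they need not be $4$-choosable. In fact, some planar graphs are not even $(4,3)$-choosable \cite{Mirzakhani} (see also \cite{SR}). Kratochv\'il, Tuza, and Voigt \cite{KTV}, who introduced choosability with separation, proved that all planar graphs are $(4,1)$-choosable. They asked about the one remaining case for lists of size four.

\begin{question}[\cite{KTV}]\label{q:42}
Is every planar graph $(4,2)$-choosable?
\end{question}

Several partial results are known. Kierstead and Lidick\'y \cite{KL} strengthened the $(4,1)$ theorem by allowing lists of size three on an independent set. Berikkyzy et al.\ \cite{Berikkyzy}, who state the positive answer as a conjecture, proved it for planar graphs with no chorded $\ell$-cycle, for each $\ell\in\{5,6,7\}$. The work closest to ours is that of Smith-Roberge \cite{SR}, which restricts the lists instead of the graph. She calls a triangle \emph{offensive} if its three lists have exactly two colors in common.

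\begin{theorem}[\cite{SR}]\label{thm:SR}
Let $L$ be a $(4,2)$-list assignment of a planar graph $G$. If some clique of $G$ meets every offensive triangle, then $G$ has an $L$-coloring.
\end{theorem}

Conflict assignments are the correspondence assignments of Dvo\v{r}\'ak and Postle \cite{DP}. If each edge $uv$ is replaced by $|M_{uv}|$ parallel edges, they also become instances of the \emph{single-conflict coloring} problem of Dvo\v{r}\'ak, Esperet, Kang, and Ozeki \cite{DEKO}, in which each edge of a multigraph forbids one pair of colors. Bradshaw and Masa\v{r}\'ik \cite{BM} bounded the number of colors needed in this problem for degenerate multigraphs, and their bound is strongest when the conflicts on parallel edges are suitably restricted, as they are in a matching. These estimates grow with the maximum degree, whereas for planar graphs one hopes for exact answers.

With one conflict per edge, the exact answer is four: an orientation of maximum out-degree three gives the upper bound \cite{DEKO}, and an example of Hell and Zhu \cite{HZ} gives the lower bound. With two conflicts per edge, four colors are no longer enough.

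\begin{theorem}[\cite{SR}]\label{thm:SRneg}
Some planar graph has a $(4,2)$-conflict assignment that admits no coloring.
\end{theorem}

Hence a positive answer to Question \ref{q:42} must use more about the lists than the number of conflicts on each edge.

\subsection{Our results}
Our main result answers Question \ref{q:42}.

\begin{theorem}\label{thm:main}
Every planar graph is $(4,2)$-choosable.
\end{theorem}

The only additional property of lists that the proof uses concerns triangles.

\begin{definition}\label{def:consistent}
A conflict assignment with at most two conflicts on each edge is \emph{consistent} if the following holds for every triangle in which each edge has a conflict and some edge has two. Whenever a color at one vertex of the triangle conflicts with a color at each of the other two vertices, those two colors conflict with each other.
\end{definition}

This is a variant of the consistency condition of Dvo\v{r}\'ak and Postle \cite{DP}. A conflict assignment that comes from a $(4,2)$-list assignment is consistent, because equality of colors is transitive. We prove the following strengthening of Theorem \ref{thm:main}.

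\begin{theorem}\label{thm:general}
Let $G$ be a graph with no $K_5$ minor, equipped with a consistent $(4,2)$-conflict assignment. Then $G$ has a coloring, and every coloring of a clique on at most three vertices extends to a coloring of $G$.
\end{theorem}

\begin{corollary}\label{cor:K5}
Every graph with no $K_5$ minor is $(4,2)$-choosable.
\end{corollary}

Theorem \ref{thm:general} also contains the bound of four colors for planar graphs with one conflict per edge, since consistency is then vacuous. By Theorem \ref{thm:SRneg}, the consistency assumption cannot be dropped.

Like the proof of Theorem \ref{thm:SR}, our proof uses Thomassen's method \cite{Thomassen} of removing vertices from the outer cycle, where the lists have size three. In the usual form of this method, the outer cycle contains a precolored edge and one removes vertices next to that edge. This step fails at an offensive triangle. We instead allow three vertices with lists of size two, placed anywhere on the outer cycle. We color one of them so as to spare one of its two neighbors on the cycle, and the shortage passes to the other neighbor. Consistency ensures that this neighbor again has a color that spares one of its own neighbors. The difficulty comes from chords of the outer cycle. We overcome it by finding a region behind a chord that forbids at most one coloring of the chord, and then working with a largest such region. Short lists at distant vertices of the outer cycle were studied for $5$-list-coloring by Postle and Thomas \cite{PT1,PT3}, from whom we borrow the word \emph{canvas}.

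Theorem \ref{thm:main} is best possible in both parameters, as there are planar graphs that are not $(4,3)$-choosable \cite{Mirzakhani} and planar graphs that are not $(3,2)$-choosable \cite{Skrekovski}. Since $K_{2,4}$ is not $(2,1)$-choosable, we now know for every pair $k\ge s\ge1$ other than $(3,1)$ whether all planar graphs are $(k,s)$-choosable. That last case is a question of \v{S}krekovski \cite{Skrekovski}, which we do not resolve.

\section{Consistent conflicts}

From now on, every edge has at most two conflicts. We regard the lists of distinct vertices as disjoint, so that a color determines the vertex to which it belongs. An edge is \emph{empty} if it has no conflict, \emph{double} if it has two conflicts, and \emph{light} if it is not double. A color $c$ \emph{hits} a vertex $v$ if $c$ conflicts with a color of $v$. As the conflicts on an edge form a matching, $c$ conflicts with at most one color of $v$.

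When we delete a color from a list, we also delete all conflicts containing it. To \emph{fix} a vertex that has already been colored is to delete all of its other colors. The following fact is immediate from Definition \ref{def:consistent}, and we use it without further mention.

\begin{observation}\label{obs:closed}
Consistency is preserved by deleting vertices, deleting colors, and adding empty edges.
\end{observation}

A \emph{near-triangulation} is a plane graph whose outer face is bounded by a cycle and whose other faces are bounded by triangles. The outer cycle is its \emph{boundary}, and the vertices not on the boundary are \emph{inner}. We also count $K_2$ as a near-triangulation that is equal to its own boundary.

A \emph{chord} is an edge that joins two boundary vertices but is not a boundary edge. A chord $uv$ divides a near-triangulation into two smaller near-triangulations that meet in the edge $uv$. We call these the \emph{sides} of the chord. A vertex lies \emph{properly} in a side if it belongs to that side and is neither $u$ nor $v$.

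\begin{definition}
A \emph{canvas} is a near-triangulation with a consistent conflict assignment in which every list is nonempty and every inner vertex has at least four colors. A vertex of a canvas is \emph{short} if it has fewer than three colors. The \emph{deficiency} of a canvas is the sum of $3-|L(v)|$ over its short vertices $v$.
\end{definition}

Let $G\ne K_2$ be a canvas, and let $u$ be a boundary vertex that lies on no chord. The neighbors of $u$, in their order around $u$, form a path that we call the \emph{link} of $u$. Its ends are the two neighbors of $u$ on the boundary, and its other vertices are inner. The graph $G-u$ is a near-triangulation, whose boundary is obtained by replacing $u$ and its two boundary edges with the link.

To \emph{peel $u$ with} a color $c\in L(u)$ is to delete $u$, along with every color that conflicts with $c$. Any coloring of the result extends to $G$ by giving $u$ the color $c$. Each inner vertex of the link keeps at least three colors. Therefore, \emph{only the two ends of the link can become short or contribute more to the deficiency}, and the result is a canvas if their lists remain nonempty.

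The next lemma produces a light boundary edge after a vertex is peeled. It is the only place where we use consistency.

\begin{lemma}\label{lem:light}
Let $u$ be a boundary vertex of a canvas that lies on no chord, let $v$ be an end of the link of $u$, and let $z$ be the vertex next to $v$ on the link. Let $c\in L(u)$, and suppose that $z$ is inner or $c$ hits $z$. Suppose also that one of the following holds:
\begin{enumerate}
\item[(i)] $c$ hits $v$;
\item[(ii)] $c$ does not hit $v$, the edge $uv$ is double, and $v$ has exactly two colors.
\end{enumerate}
Then, after $u$ is peeled with $c$, either $vz$ is light, or $z$ has at least four colors and $vz$ can be made light by deleting one of them.
\end{lemma}

\begin{proof}
If $c$ does not hit $z$, then $z$ is inner and keeps at least four colors. If $vz$ is still double, we delete a color of $z$ that belongs to one of its conflicts.

Now suppose that $c$ hits $z$. We may assume that $vz$ is double before the peeling. Then the triangle $uvz$ has a double edge and no empty edge, so the consistency condition applies to it.

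In case (i), the colors deleted from $v$ and $z$ both conflict with $c$, so they conflict with each other. The peeling removes this conflict and leaves $vz$ light.

In case (ii), each of the two colors of $v$ conflicts both with a color of $u$ other than $c$ and with a color of $z$. By consistency, $uz$ has two conflicts that do not contain $c$. Since $c$ hits $z$, the edge $uz$ has a third conflict, a contradiction.
\end{proof}

\section{Planar graphs}

We say that a side of a chord is \emph{occupied} if some short vertex lies properly in it.

\begin{definition}
An \emph{exit} of a canvas is an ordered pair $(y,y')$ such that $y$ is short, $yy'$ is a light boundary edge, and for every chord incident with $y$, the side containing $y'$ is occupied.
\end{definition}

Informally, an exit is a light boundary edge at a short vertex that no chord cuts off from the other short vertices. We can now state the theorem that we prove by induction.

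\begin{theorem}\label{thm:canvas}
A canvas has a coloring if it is of one of the following three types.
\begin{enumerate}
\item[(A)] There are exactly two short vertices, each with one color, and they are the ends of an empty boundary edge.
\item[(B)] There are at most two short vertices, and at most one of them has only one color.
\item[(C)] There are exactly three short vertices, each with two colors, and there is an exit.
\end{enumerate}
\end{theorem}

Type (A) is the case of a precolored boundary edge. In type (C), the exit is needed to exclude a triangle with three equal lists of size two. The condition on chords is needed because such a triangle could otherwise be given a light boundary edge by attaching one more vertex. We will often use the following remark:
\begin{equation}\label{eq:def}
\parbox{0.85\textwidth}{\itshape A canvas of deficiency at most three is either of type \textup{(B)} or has exactly three short vertices, each with two colors.}
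\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:canvas}]
Let $G$ be a counterexample with as few vertices as possible. Thus $G$ has no coloring, while every smaller canvas of type (A), (B), or (C) has one. Clearly $G\ne K_2$. By deleting colors, we may assume that each boundary vertex has at most three colors. If $G$ is of type (B), we may also assume that some vertex has exactly one color: if none does, we shrink the list of a short vertex, or of any boundary vertex if there is no short one.

\begin{claim}\label{cl:occupied}
Both sides of every chord of $G$ are occupied.
\end{claim}

\begin{claimproof}
Suppose that a chord $uv$ has sides $G_1$ and $G_2$, where $G_2$ is not occupied. Then $G_1$ contains all short vertices. We check that $G_1$ has the same type as $G$, which is clear for types (A) and (B).

For type (C), let $(y,y')$ be an exit of $G$. If $y'$ lay properly in $G_2$, then $y$ would be an end of the chord $uv$, and $G_2$ would be occupied by the definition of an exit. So $yy'$ is a boundary edge of $G_1$. Every chord of $G_1$ is a chord of $G$, and $G_1$ contains all short vertices, so $(y,y')$ is an exit of $G_1$.

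Hence $G_1$ has a coloring. After we fix $u$ and $v$, the canvas $G_2$ is of type (A). So the coloring extends to $G$, a contradiction.
\end{claimproof}

\begin{claim}\label{cl:triangle}
No triangle of $G$ has a vertex in its interior. Consequently, suppose that $H\subseteq G$ is a near-triangulation, that $u$ is a boundary vertex of $H$ lying on no chord of $H$, and that $v$ is an end of the link of $u$ in $H$. Then no chord of $H-u$ joins $v$ to another vertex of this link.
\end{claim}

\begin{claimproof}
Suppose that a triangle $T$ has a vertex in its interior. Deleting all vertices inside $T$ leaves a smaller canvas of the same type as $G$, which we color. Consider the canvas formed by $T$ and its interior, with the vertices of $T$ fixed. Peeling one vertex of $T$ with its color leaves a canvas of type (A). So the coloring extends to $G$, a contradiction.

For the second statement, let $z$ be the vertex next to $v$ on the link. If a chord of $H-u$ joined $v$ to a vertex $x$ of the link, then $x\ne z$, and $z$ would lie inside the triangle $uvx$.
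\end{claimproof}

\begin{claim}\label{cl:typeC}
$G$ is of type \textup{(C)}.
\end{claim}

\begin{claimproof}
Otherwise, some boundary vertex $u$ has a single color $c$, and there is at most one other short vertex. By Claim \ref{cl:occupied}, $u$ lies on no chord. Let $v$ and $w$ be the ends of its link, and peel $u$ with $c$.

Suppose that $G$ is of type (A). One of $v,w$ is the second short vertex and is not hit by $c$, and the other keeps at least two colors. So $G-u$ is of type (B), a contradiction.

Suppose that $G$ is of type (B). Then $v$ and $w$ had at least two colors each, so $G-u$ is a canvas of deficiency at most three. Since it has no coloring, \eqref{eq:def} shows that it has three short vertices, each with two colors. Two of these must be $v$ and $w$, and $c$ must hit both. Let $z$ be the vertex next to $v$ on the link. Either $z$ is inner or $z=w$, so we can make $vz$ light by Lemma \ref{lem:light}(i). By Claim \ref{cl:triangle}, every chord of $G-u$ incident with $v$ has its other end outside the link. Hence the short vertex $w$ lies properly in the side that contains $z$. Thus $(v,z)$ is an exit and $G-u$ is of type (C), a contradiction.
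\end{claimproof}

For the rest of the proof, let $(y,y')$ be an exit of $G$, and let $d_1$ and $d_2$ be the two short vertices other than $y$. As $y$ has two colors and $yy'$ is light, we can choose a color $c\in L(y)$ that does not hit $y'$.

\begin{claim}\label{cl:nochord}
The vertex $y$ lies on no chord of $G$.
\end{claim}

\begin{claimproof}
Otherwise, choose a chord $yx$ whose side $G_2$ containing $y'$ is as small as possible, and let $G_1$ be its other side. By Claim \ref{cl:occupied}, one of $d_1,d_2$ lies properly in each side. If we replace $L(y)$ by $\{c\}$, then $G_1$ is of type (B), so $G_1$ has a coloring that gives $y$ the color $c$.

By the choice of $x$, the vertex $y$ lies on no chord of $G_2$. In $G_2$, we fix $x$ and peel $y$ with $c$. Neither $x$ nor $y'$ is hit, so the short vertices that remain are $x$ and one of $d_1,d_2$. This canvas is of type (B), so $G$ has a coloring, a contradiction.
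\end{claimproof}

A \emph{pocket} is a side $H$ of a chord of $G$ such that $y$ is the only short vertex lying properly in $H$. If the chord is $uv$, then a \emph{bad pair} of $H$ is a pair $(a,b)\in L(u)\times L(v)$ of nonconflicting colors that does not extend to a coloring of $H$.

\begin{claim}\label{cl:matching}
Two distinct bad pairs of a pocket have no color in common.
\end{claim}

\begin{claimproof}
Let $H$ be a pocket with chord $uv$. By symmetry, suppose that $(a,b_1)$ and $(a,b_2)$ are bad pairs with $b_1\ne b_2$. Replace $L(u)$ by $\{a\}$ and $L(v)$ by $\{b_1,b_2\}$. Then $a$ does not hit $v$, and the short vertices of $H$ are $u$, $v$, and $y$. We obtain a contradiction by coloring $H$.

First suppose that $u$ lies on no chord of $H$. Let $u'\ne v$ be the other end of its link in $H$, and peel $u$ with $a$. The result is a canvas of deficiency at most three. By \eqref{eq:def}, we may assume that it has three short vertices with two colors each, which must be $u'$, $y$, and $v$. In particular, $y\ne u'$, so $yy'$ is a light boundary edge of $H-u$. By Claim \ref{cl:nochord}, any chord of $H-u$ incident with $y$ ends at a vertex of the link of $u$ other than $u'$ and $v$. Such a chord has $u'$ properly in one side and $v$ properly in the other. Hence $(y,y')$ is an exit, and $H-u$ is of type (C).

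Now suppose that $u$ lies on a chord of $H$. Choose such a chord $uw$ whose side $H_2$ in $H$ containing $v$ is as small as possible. The other side $H_1$ is also a side of $uw$ in $G$, so $y$ lies properly in $H_1$ by Claim \ref{cl:occupied}. The short vertices of $H_1$ are $u$ and $y$, so $H_1$ is of type (B) and has a coloring. In $H_2$, the vertex $u$ lies on no chord. We fix $w$ and peel $u$ with $a$. The only short vertices that remain are $w$, with one color, and $v$, with two colors. This canvas is of type (B), so the coloring extends to $H$.
\end{claimproof}

We call a pocket \emph{tame} if it has at most one bad pair. By Claim \ref{cl:matching}, a pocket is tame whenever some color belongs to all of its bad pairs.

\begin{claim}\label{cl:tame}
There is a tame pocket.
\end{claim}

\begin{claimproof}
Let $t\ne y'$ be the other neighbor of $y$ on the boundary of $G$. First suppose that some pocket $H$ has a chord $tx$ incident with $t$. Fix nonconflicting colors at $t$ and $x$ such that the color at $t$ does not conflict with $c$. Then $c$ hits neither $t$ nor $y'$, so peeling $y$ with $c$ turns $H$ into a canvas of type (A). Hence every bad pair of $H$ contains a color of $t$ that conflicts with $c$. There is at most one such color, so $H$ is tame.

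Now suppose that no pocket has its chord incident with $t$. Peel $y$ with $c$ in $G$. As $y'$ is not hit, the result is a canvas of deficiency at most three. It has no coloring, so by \eqref{eq:def} its short vertices are three distinct vertices $t,d_1,d_2$, and $c$ hits $t$.

Let $z$ be the vertex next to $t$ on the link of $y$. The boundary of $G$ contains the four vertices $y,t,d_1,d_2$. So if $z=y'$, then $ty'$ is a chord and the triangle $tyy'$ is a pocket, contrary to our assumption. Hence $z$ is inner, and we can make $tz$ light by Lemma \ref{lem:light}(i).

By Claim \ref{cl:triangle}, every chord of $G-y$ incident with $t$ is a chord of $G$. Its side in $G$ that contains $y$ and $z$ is not a pocket, so $d_1$ or $d_2$ lies properly in that side. Thus $(t,z)$ is an exit and $G-y$ is of type (C), a contradiction.
\end{claimproof}

Choose a tame pocket $H$ with as many vertices as possible. Let $uv$ be its chord, and let $G'$ be the other side of $uv$. The short vertices of $G'$ are $d_1$ and $d_2$, so $G'$ is of type (B) and has a coloring. Since $G$ has no coloring, $H$ has a bad pair $(a,b)\in L(u)\times L(v)$. This bad pair is unique, and therefore
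\begin{equation}\label{eq:forced}
\text{every coloring of $G'$ gives $u$ the color $a$ and $v$ the color $b$.}
\end{equation}

\begin{claim}\label{cl:maximal}
If a chord of $G'$ is incident with $u$ or $v$, then each of its two sides in $G'$ properly contains one of $d_1,d_2$.
\end{claim}

\begin{claimproof}
By symmetry, consider a chord $uw$ of $G'$. Its side that does not contain $v$ is also a side in $G$, and so it is occupied by Claim \ref{cl:occupied}. Suppose that the side $J$ containing $v$ is not occupied. Then $H\cup J$ is a pocket with chord $uw$. Fix nonconflicting colors at $u$ and $w$, where the color at $u$ is not $a$. Then $J$ is of type (A) and has a coloring, which extends to $H$ because $u$ does not have the color $a$. Hence $a$ belongs to every bad pair of $H\cup J$. So $H\cup J$ is a tame pocket larger than $H$, a contradiction.
\end{claimproof}

Let $s\ne v$ be the other neighbor of $u$ on the boundary of $G'$.

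\begin{claim}\label{cl:stuck}
Both $u$ and $v$ have three colors, and the edge $uv$ is double. Furthermore, $a$ hits neither $v$ nor $s$, and $b$ does not hit $u$.
\end{claim}

\begin{claimproof}
Delete $a$ from $L(u)$. By \eqref{eq:forced}, the resulting canvas on $G'$ has no coloring. If $u$ were one of $d_1,d_2$, then this canvas would be of type (B). So $u$ had three colors, and there are now three short vertices $u,d_1,d_2$ with two colors each. If $uv$ or $us$ were now light, then $(u,v)$ or $(u,s)$ would be an exit by Claim \ref{cl:maximal}, and the canvas would be of type (C). Hence both edges are still double after the deletion of $a$, which means that $a$ hits neither $v$ nor $s$. The statements about $v$ and $b$ follow by symmetry.
\end{claimproof}

We now delete $b$ from $L(v)$. By Claim \ref{cl:stuck}, $v$ is left with two colors, $uv$ is still double, and $a$ does not hit $v$. This is the situation of Lemma \ref{lem:light}(ii). We will find a coloring of $G'$ that gives $u$ the color $a$. As $v$ no longer has the color $b$, this will contradict \eqref{eq:forced}.

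\smallskip
\noindent\textbf{Case 1: $u$ lies on no chord of $G'$.}
Peel $u$ with $a$. Neither $v$ nor $s$ is hit, so the short vertices of $G'-u$ are $v,d_1,d_2$, each with two colors.

Let $z$ be the vertex next to $v$ on the link of $u$. The boundary of $G'$ contains the four vertices $u,v,d_1,d_2$. So if $z=s$, then $vs$ is a chord of $G'$ with the triangle $uvs$ as a side, contrary to Claim \ref{cl:maximal}. Hence $z$ is inner, and we can make $vz$ light by Lemma \ref{lem:light}(ii).

By Claim \ref{cl:triangle}, every chord of $G'-u$ incident with $v$ is a chord of $G'$. By Claim \ref{cl:maximal}, each of its sides properly contains $d_1$ or $d_2$. Thus $(v,z)$ is an exit, and $G'-u$ is of type (C). This gives the required coloring.

\smallskip
\noindent\textbf{Case 2: $u$ lies on a chord of $G'$.}
Among the chords of $G'$ incident with $u$, choose $uw$ so that its side $J$ containing $v$ is as small as possible, and choose $uw'$ so that its side $J'$ containing $s$ is as small as possible. It may happen that $w=w'$. By Claim \ref{cl:maximal}, we may assume that $d_1$ lies properly in $J$ and $d_2$ lies properly in $J'$. The vertex $u$ lies on no chord of $J$ and on no chord of $J'$.

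We first color $J$. Peel $u$ with $a$ in $J$. If $a$ does not hit $w$, then the short vertices of $J-u$ are $v$ and $d_1$, and $J-u$ is of type (B). Otherwise, the short vertices are $v,d_1,w$, each with two colors. Let $z$ be the vertex next to $v$ on the link of $u$ in $J$. Either $z$ is inner or $z=w$, so we can make $vz$ light by Lemma \ref{lem:light}(ii). By Claim \ref{cl:triangle}, every chord of $J-u$ incident with $v$ has its other end outside the link, so $w$ lies properly in the side that contains $z$. Thus $(v,z)$ is an exit, and $J-u$ is of type (C). In both cases, $J$ has a coloring that gives $u$ the color $a$.

If $w\ne w'$, then the part of $G'$ between the chords $uw$ and $uw'$ is a near-triangulation containing none of $v,d_1,d_2$. After we fix $u$ and $w$, it is a canvas of type (A), so the coloring extends to it.

Finally, in $J'$ we fix $w'$ and peel $u$ with $a$. Neither $w'$ nor $s$ is hit, so the short vertices of $J'-u$ are $w'$, with one color, and $d_2$, with two colors. This canvas is of type (B), so the coloring extends to all of $G'$.

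\smallskip
Both cases contradict \eqref{eq:forced}, and the theorem follows.
\end{proof}

We can now deduce the planar case of Theorem \ref{thm:general}. Since a $(4,2)$-list assignment gives a consistent $(4,2)$-conflict assignment, this also proves Theorem \ref{thm:main}.

\begin{corollary}\label{cor:planar}
Let $G$ be a planar graph with a consistent $(4,2)$-conflict assignment, and let $Q$ be a possibly empty clique on at most three vertices. Then every coloring of $Q$ extends to a coloring of $G$.
\end{corollary}

\begin{proof}
Graphs on at most three vertices can be colored greedily. Otherwise, by adding empty edges, we may assume that $G$ is a plane triangulation. Choose a triangle $T$ containing $Q$, and extend the coloring of $Q$ to $T$ greedily. The subgraph formed by $T$ and its interior, and the subgraph formed by $T$ and its exterior, can each be drawn as a near-triangulation with boundary $T$. In each of them, we fix the vertices of $T$ and peel one of these vertices with its color. This leaves a canvas of type (A), which has a coloring by Theorem \ref{thm:canvas}.
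\end{proof}

\section{Graphs with no $K_5$ minor}

To finish the proof of Theorem \ref{thm:general}, we use Wagner's structure theorem, in the same way that \v{S}krekovski \cite{SkrekovskiK5} used it for $5$-choosability. A graph $G$ is obtained by \emph{pasting} its induced subgraphs $G_1$ and $G_2$ \emph{along} $S$ if $G=G_1\cup G_2$ and $S=G_1\cap G_2$. The \emph{Wagner graph} is the cubic graph formed from an $8$-cycle by joining each pair of opposite vertices.

\begin{theorem}[{\cite{Wagner}; see \cite[Theorem 7.3.4]{Diestel}}]\label{thm:wagner}
Every edge-maximal graph with no $K_5$ minor on at least four vertices can be constructed from plane triangulations and copies of the Wagner graph by repeatedly pasting along triangles and copies of $K_2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We show that every coloring of a possibly empty clique $Q$ on at most three vertices extends to $G$. We may assume that $G$ has at least four vertices. By adding empty edges, we may also assume that $G$ is edge-maximal with no $K_5$ minor. We use induction on the construction in Theorem \ref{thm:wagner}.

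If $G$ is a plane triangulation, then we apply Corollary \ref{cor:planar}. If $G$ is the Wagner graph, then each vertex has four or more colors and three neighbors, so the coloring extends greedily. Otherwise, $G$ is obtained by pasting $G_1$ and $G_2$ along a clique $S$ on two or three vertices. As $Q$ is a clique, it is contained in one of these two graphs, say $G_1$. By induction, the coloring of $Q$ extends to $G_1$, and the resulting coloring of $S$ extends to $G_2$. Together these give a coloring of $G$.
\end{proof}

\end{document}
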